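\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\lk}{lk}
\newcommand{\mc}{\mathcal}
\newcommand{\M}{\mc{M}}
\newcommand{\Lie}{\mc{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Du}{\mc{D}'_{E_u^*}}
\newcommand{\Ds}{\mc{D}'_{E_s^*}}
\newcommand{\SRB}{\Omega_{\mathrm{SRB}}}
\newcommand{\llangle}{\langle\!\langle}
\newcommand{\rrangle}{\rangle\!\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\rt}{\mathfrak{t}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

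\title{Jordan blocks at zero for three-dimensional Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Jordan structures occur at the zero resonance on $1$-forms among the time changes of an arbitrary transitive Anosov flow on a closed oriented $3$-manifold. A generic time change is semisimple, as conjectured by Ceki\'c and Paternain, so their table of geometric multiplicities computes the generic order of vanishing of the Ruelle zeta function at zero. Every other list of block sizes compatible with that table also occurs, on a uniformly dense submanifold of explicit codimension. In particular, the order of vanishing is unbounded on the time changes of the geodesic flow of any negatively curved surface. For a generic transitive Anosov flow with orientable foliations we show that the order is $\max(b_1,1)-3$. The proofs rest on an asymptotic factorisation, near a closed orbit, of the product of a resonant and a coresonant form.
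\end{abstract}

\maketitle

\section{Introduction}

The generator of an Anosov flow is not a normal operator on the anisotropic spaces where its spectrum is discrete. Each resonance therefore has a geometric multiplicity, which counts Jordan blocks, and an algebraic multiplicity, which adds up their sizes. The periodic orbits see the algebraic one, since it governs the zeros and poles of the Ruelle zeta function.

For transitive flows in dimension three, Ceki\'c and Paternain \cite{CP25} computed the number of Jordan blocks at zero in cohomological terms. Here we determine the possible sizes of the blocks, and how often each list of sizes occurs.

\subsection{Algebraic multiplicities of resonant forms}

Throughout, $\M$ is a closed connected oriented $3$-manifold with first Betti number $b_1$, and $X$ is a smooth vector field whose flow $\varphi_t$ is Anosov and transitive. We write $T\M=\R X\oplus E_s\oplus E_u$ for the invariant splitting and $E_{u/s}^*$ for the annihilator of $\R X\oplus E_{u/s}$. Let $\Omega^k$ be the bundle of complex $k$-forms and let $\Omega_0^k=\Omega^k\cap\ker\iota_X$. Put
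\[
\Res^{k,\infty}=\{u\in\mc{D}'(\M;\Omega^k)\mid \WF(u)\subset E_u^*,\ \Lie_X^qu=0\text{ for some }q\},\qquad
\Res^k=\Res^{k,\infty}\cap\ker\Lie_X.
\]
A subscript $0$ imposes $\iota_Xu=0$, and a subscript $*$ replaces $E_u^*$ by $E_s^*$, giving the \emph{coresonant} forms. All these spaces have finite dimension \cite{FS11,DZ16}. We denote by $m_1,m_1^\infty,m_{1,0},m_{1,0}^\infty$ the dimensions of $\Res^1,\Res^{1,\infty},\Res^1_0,\Res_0^{1,\infty}$. The action of $\Lie_X$ on $\Omega_0^1$ is \emph{semisimple} if $m_{1,0}^\infty=m_{1,0}$.

The Ruelle zeta function $\prod_\gamma(1-e^{-sT_\gamma})$, a product over primitive closed orbits, continues meromorphically to $\C$ \cite{GLP13,DZ16}. If $E_s$ is orientable, its order of vanishing at zero is
\begin{equation}\label{eq:order}
m_{\mathrm R}(0)=m_{1,0}^\infty-2,
\end{equation}
by \cite[Section 3]{DZ17} and \cite[Proposition 3.1]{CP25}. \emph{All statements about $m_{\mathrm R}(0)$ below assume that $E_s$ is orientable}; the other statements do not.

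Let $\SRB^\pm$ be the Sinai--Ruelle--Bowen probability measures of $\pm X$, viewed as $3$-forms. The forms $\omega^\pm=\iota_X\SRB^\pm$ are closed. When both are exact, the \emph{helicity} is $\mc{H}(X)=\int_\M\tau^+\wedge\omega^-$, where $d\tau^+=\omega^+$ and $\WF(\tau^+)\subset E_u^*$. In the five cases heading the table below, \cite[Theorem 1.1]{CP25} gives, in order,
\begin{equation}\label{eq:CP}
m_{1,0}=b_1-1,\ b_1,\ b_1,\ b_1,\ b_1+1,\qquad m_1=b_1,\ b_1,\ b_1+1,\ b_1+1,\ b_1+1.
\end{equation}
In the fifth case it also gives $\omega^+\in d(\Res_0^1)$ and $\omega^-\in d(\Res^1_{0*})$.

Let $\mc{T}=C^\infty(\M;\R_{>0})$ with the $C^\infty$ topology. A time change $X\mapsto fX$, $f\in\mc{T}$, preserves the five cases, the bundles $E^*_{u/s}$ and the space $\Res_0^1$. Hence $\Lie_{fX}$ has exactly $m:=m_{1,0}$ Jordan blocks on $\Res_0^{1,\infty}(fX)$. For integers $\mathbf{k}=(k_1\geq\dots\geq k_m\geq1)$, let $\mc{T}_{\mathbf k}$ be the set of $f$ for which these blocks have sizes $k_1,\dots,k_m$.

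\begin{theorem}\label{thm:main}
Let $X$ generate a transitive Anosov flow on $\M$.
\begin{enumerate}
\item[1.] For $f$ in an open and dense subset of $\mc{T}$, the action of $\Lie_{fX}$ on $\Omega_0^1$ is semisimple, and the \textbf{algebraic} multiplicities of $fX$ are as follows.
\begin{center}\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
{\rm\textbf{Cases}} & $[\omega^+]\neq0$ & $[\omega^+]\neq0$ & $[\omega^+]=0$ & $[\omega^\pm]=0$ & $[\omega^\pm]=0$\\
 & $[\omega^-]\neq0$ & $[\omega^-]=0$ & $[\omega^-]\neq0$ & $\mc{H}(X)\neq0$ & $\mc{H}(X)=0$\\
\hline\hline
$m_{1,0}^\infty$ & $b_1-1$ & $b_1$ & $b_1$ & $b_1$ & $b_1+1$\\ \hline
$m_1^\infty$ & $b_1$ & $b_1+1$ & $b_1+1$ & $b_1+1$ & $b_1+2$\\ \hline
$m_{\mathrm R}(0)$ & $b_1-3$ & $b_1-2$ & $b_1-2$ & $b_1-2$ & $b_1-1$\\ \hline
\end{tabular}
\end{center}
\smallskip
\item[2.] For every $\mathbf k$, the set $\mc{T}_{\mathbf k}$ is non-empty, and is dense in $\mc{T}$ for the uniform norm. It is a submanifold of $\mc{T}$ of codimension $\sum_{i=1}^m(2i-1)(k_i-1)$.
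\end{enumerate}
\end{theorem}

Here a submanifold of codimension $c$ is locally the zero set of a smooth map to $\R^c$ with surjective differential.

Item 1 proves \cite[Conjecture 1.3]{CP25}. Semisimplicity was previously established for contact flows by Dyatlov and Zworski \cite{DZ17}, for certain perturbations of these in \cite{CP20,CP25}, and for generic time changes of quasi-Fuchsian flows, whose weak bundles are smooth, in \cite[Theorem 1.5]{CP25}. Humbert and Tao \cite{HT26} obtain generic results for geodesic flows by varying a representation or the metric, and J\'ez\'equel \cite{Je26} studies resonant states of generic expanding maps.

Item 2 says that \eqref{eq:CP} is the only constraint on the Jordan structure that survives time changes. The closest earlier result is \cite[Theorem 1.4]{CP20}, which gives non-semisimple time changes of geodesic flows of hyperbolic surfaces, without determining their blocks. From \eqref{eq:order} we obtain:

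\begin{corollary}\label{cor:orders}
If $m\geq1$, the orders of vanishing $m_{\mathrm R}(0)$ of the time changes of $X$ are exactly the integers $\geq m-2$, and each is attained with $f$ uniformly as close to $1$ as desired. If $m=0$, the order is always $-2$.
\end{corollary}

\subsection{Products of resonant and coresonant forms}

Fix a smooth real $1$-form $\alpha$ with $\alpha(X)=1$, and bases of real forms $u_1,\dots,u_m$ of $\Res_0^1$ and $v_1,\dots,v_m$ of $\Res_{0*}^1$. Ceki\'c and Paternain asked whether the product of two non-zero elements of these spaces can vanish, and observed that their conjecture holds if it cannot. We prove more.

\begin{theorem}\label{thm:product}
For every non-zero complex matrix $(C_{ij})$, the distribution $\sum C_{ij}\,\alpha\wedge u_j\wedge v_i$ is not a measure on any non-empty open set. In particular, $u\wedge v$ has full support whenever $u\in\Res_0^1$ and $v\in\Res_{0*}^1$ are non-zero.
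\end{theorem}

Resonant states have full support by Weich \cite{We17}, and Lefeuvre and Potrie \cite[Corollary 1.5]{LP26} proved a leafwise version of this. However, Delarue \cite{De26} showed that full support and the wavefront set conditions do not prevent a product from vanishing. Non-vanishing results for products appear in \cite{CDDP22} for hyperbolic $3$-manifolds, and in \cite[Section 8]{CP25} for smooth weak bundles, where suitable coordinates turn the product into a tensor product. We keep this last idea. Such coordinates are not smooth in general, so we recover the tensor product in a limit, along orbits that follow a closed orbit for a long time.

\subsection{Generic flows}

Let $\mathscr{A}$ be the set of transitive Anosov vector fields on $\M$. By structural stability it is open in $C^\infty(\M;T\M)$. If the orbits are allowed to move as well, the generic order of vanishing depends only on $\M$.

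\begin{theorem}\label{thm:generic}
For $X$ in an open and dense subset of $\mathscr{A}$, we have $m_{1,0}^\infty=m_{1,0}=\max(b_1-1,0)$. For such $X$, $m_{\mathrm R}(0)=b_1-3$ if $b_1\geq1$, and $m_{\mathrm R}(0)=-2$ if $b_1=0$.
\end{theorem}

The variations of $[\omega^\pm]$ and $\mc{H}$ were shown to be non-degenerate at volume preserving flows in \cite[Sections 5 and 9]{CP25}. At dissipative flows a product of distributions is again the obstacle, as is pointed out there.

\subsection{Examples}

The geodesic flow of a closed oriented negatively curved surface $S$ has $m=b_1(S)$ and $m_{\mathrm R}(0)=-\chi(S)$ \cite{DZ17}. By Corollary \ref{cor:orders}, its time changes realise every order $\geq-\chi(S)$. The Gaussian thermostat on $S$ driven by a non-zero harmonic $1$-form has $m=b_1(S)-1$, and has order $-\chi(S)-1$ when the form is small \cite[Theorem 1.6]{CP25}. Theorem \ref{thm:main} gives this order for forms of any size, after a generic time change.

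\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} collects facts on distributions and on the resolvent.
\item Section \ref{sec:leaves} shows that a resonant $1$-form is determined by its pullback to any stable arc.
\item Section \ref{sec:local} contains the analysis near a closed orbit and proves Theorem \ref{thm:product}.
\item Section \ref{sec:jordan} encodes the Jordan structure in a matrix of power series, shows that all its finite jets can be prescribed, and proves Theorem \ref{thm:main}.
\item Section \ref{sec:generic} proves Theorem \ref{thm:generic}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Pullbacks of distributions}

For a closed cone $\Gamma$, let $\mc{D}'_\Gamma$ be the space of distributions with wavefront set in $\Gamma$, with convergence as in \cite[Definition 8.2.2]{Ho90}. A subset is \emph{bounded} if it is bounded in $\mc{D}'$ and for each seminorm $\sup_{\zeta\in V}|\zeta|^k|\widehat{\chi w}(\zeta)|$. Here $\chi$ is a cutoff in a chart and $V$ is a closed cone such that $\supp\chi\times V$ misses $\Gamma$. The next lemma is the pullback theorem \cite[Theorem 8.2.4]{Ho90} with parameters. It applies componentwise to sections of bundles.

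\begin{lemma}\label{lemma:pullback}
Let $\mc{I}\subset C^\infty(\mc{Y};\mc{N})$ be a compact family of maps between manifolds, and let $K\subset\mc{Y}$ be compact. Suppose that $d\iota(y)^T\xi\neq0$ whenever $\iota\in\mc{I}$, $y\in K$ and $(\iota(y),\xi)\in\Gamma$. Then $\langle\iota^*w,\psi\rangle$ is sequentially continuous in $\iota\in\mc{I}$, $w\in\mc{D}'_\Gamma(\mc{N})$ and the smooth density $\psi$ supported in $K$. For $w$ in a bounded set, $|\langle\iota^*w,\psi\rangle|\leq C\|\psi\|_{C^r}$ with uniform $C$ and $r$.
\end{lemma}

\begin{proof}
After localising in $\mc{I}$, $\mc{Y}$ and $\mc{N}$, the pairing is a constant multiple of
\[
\int\widehat w(\xi)\Big(\int e^{i\xi\cdot\iota(y)}\psi(y)\Big)d\xi.
\]
On a conic neighbourhood of the directions of $\Gamma$ the phase is uniformly non-stationary. There the inner integral is $O(\|\psi\|_{C^r}\langle\xi\rangle^{-r})$, while $\widehat w$ has a uniform polynomial bound. Elsewhere $\widehat w$ decays rapidly, uniformly in $w$. This gives the estimate, and dominated convergence gives the continuity.
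\end{proof}

Fix a Riemannian metric on $\M$ with volume form $\Omega$. Let $\mc{C}$ be the set of unit speed parametrisations $c:\R\to\M$ of strong stable leaves. By the stable manifold theorem, $\mc{C}$ is compact in $C^\infty(\R;\M)$. No non-zero covector of $E_u^*$ annihilates $E_s$, so each section $w\in\Du$ of a bundle has a restriction $w|_c$, a distributional section of that bundle along $c$. For a $1$-form, the pullback $c^*w$ retains only the component $w|_c(\dot c)$.

The conditional densities of $\Omega$ on local stable leaves are smooth, with uniformly bounded derivatives along the leaves \cite[Theorem 7]{We17}. A partition of unity therefore gives a finite measure space $(Z,d\zeta)$, curves $c_\zeta\in\mc{C}$ and a bounded family $\psi_\zeta\in C_c^\infty((-1,1))$ such that
\begin{equation}\label{eq:fubini}
\int_\M w\,\Omega=\int_Z\langle w|_{c_\zeta},\psi_\zeta\rangle\,d\zeta
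\end{equation}
for smooth functions $w$. By Lemma \ref{lemma:pullback} and approximation, \eqref{eq:fubini} holds for all $w\in\Du(\M)$; see also \cite[Lemma 3.8]{LP26}.

\subsection{The resolvent and the pairing}\label{ssec:resolvent}

Let $\mathscr{D}=\Du(\M;\Omega_0^1)$, and let $P$ be $\Lie_X$ acting on sections of $\Omega_0^1$. On these sections $\Lie_{fX}=fP$. The pairing
\[
\llangle w,v\rrangle=\int_\M\alpha\wedge w\wedge v,\qquad w\in\mathscr{D},\quad v\in\Ds(\M;\Omega_0^1),
\]
is independent of $\alpha$ and flow invariant, so the transpose of $P$ is $-P$.

We use the following facts from \cite{DZ16}; see also \cite[Section 2]{CDDP22} and \cite[Section 2]{CP25}. Let $\Pi$ and $R$ be the residue and the constant term at $s=0$ of the meromorphic continuation of $(P+s)^{-1}$. Both are sequentially continuous on $\mathscr{D}$, and hence preserve bounded sets. The operator $\Pi$ is a projector onto $\Res_0^{1,\infty}$, its transpose is a projector onto $\Res_{0*}^{1,\infty}$, and $PR=1-\Pi$.

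It follows that the pairing is non-degenerate on $\Res_0^{1,\infty}\times\Res_{0*}^{1,\infty}$. Thus $\dim\Res_{0*}^1=m$, and $P(\Res_0^{1,\infty})$ is the annihilator of $\Res_{0*}^1$ in $\Res_0^{1,\infty}$. Choose an endomorphism $S$ of $\Res_0^{1,\infty}$ with $PS=1$ on this annihilator. Then, for $w\in\mathscr{D}$,
\begin{equation}\label{eq:solve}
\llangle w,v_i\rrangle=0\text{ for all }i\quad\Longrightarrow\quad P(R+S\Pi)w=w.
\end{equation}

Finally, $\Res^{0,\infty}=\C$ by \cite[Proposition 3.1]{CP25}. The map $\iota_X:\Res^{1,\infty}\to\C$ sends the spectral projection of $\alpha$ to $1$, because $\iota_X$ commutes with the spectral projectors. Hence
\begin{equation}\label{eq:full}
m_1^\infty=m_{1,0}^\infty+1.
\end{equation}

\section{Restriction to stable leaves}\label{sec:leaves}

The next proposition is close to the support theorems of \cite{We17,LP26}. The additional point, in Item 1, is that a single component of the restriction already determines the form.

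\begin{prop}\label{prop:unique}
Let $c\in\mc{C}$ and let $I\subset\R$ be a non-empty open interval.
\begin{enumerate}
\item[1.] If $u\in\Res_0^1$ and $c^*u=0$ on $I$, then $u=0$.
\item[2.] The restriction $\SRB^+|_c$ does not vanish identically on $I$.
\end{enumerate}
The statement of Item 1 also holds for $\Res_{0*}^1$ and strong unstable leaves.
\end{prop}

\begin{proof}
We first show, in both cases, that vanishing on $I$ implies vanishing along every $c'\in\mc{C}$. The points whose backward orbit accumulates everywhere form a dense union of weak unstable leaves, so the transversal arc $c(I)$ contains such a point $q$. There are then $t_n\to\infty$ and $c_n\in\mc{C}$ with $c_n(0)=\varphi_{-t_n}q$ and $c_n\to c'$. For each $L$, the arc $c_n([-L,L])$ lies in $\varphi_{-t_n}c(I)$ when $n$ is large. Flow invariance gives vanishing on this arc, and Lemma \ref{lemma:pullback} passes it to $c'$.

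Item 2 now follows from \eqref{eq:fubini}, since $\SRB^+$ has total mass $1$.

For Item 1, let $\phi\in C^\infty(\M;\Omega_0^1)$ and write $\alpha\wedge u\wedge\phi=w\,\Omega$. Along $c\in\mc{C}$, let $Y_c$ be the vector field orthogonal to $X$ and $\dot c$ with $\Omega(X,\dot c,Y_c)=1$. Then
\[
w|_c=u|_c(\dot c)\,\phi(Y_c)-u|_c(Y_c)\,\phi(\dot c)=-u|_c(Y_c)\,\phi(\dot c).
\]
By \eqref{eq:fubini} and Lemma \ref{lemma:pullback}, there are $C$ and $r$, independent of $\phi$, such that
\begin{equation}\label{eq:leafbound}
|\llangle u,\phi\rrangle|\leq C\sup_{c\in\mc{C}}\|c^*\phi\|_{C^r([-1,1])}.
\end{equation}

We apply this to $\varphi_n^*\phi$. Write $\varphi_n\circ c=c_n\circ g_n$, now with $c_n\in\mc{C}$, $g_n(0)=0$ and $0<g_n'\leq Ce^{-\nu n}$, where $\nu>0$ is an Anosov rate. We have $\log g_n'=\sum_{j<n}l_j\circ g_j$, where the functions $l_j=\log|d\varphi_1\dot c_j|$ have uniformly bounded derivatives of all orders. Suppose that the derivatives of $g_j$ of orders $1,\dots,k$ are $O(e^{-\nu j})$. Then those of $\log g_n'$ are bounded, and so $g_n^{(k+1)}=O(e^{-\nu n})$. By induction on $k$, the form $c^*\varphi_n^*\phi=g_n^*c_n^*\phi$ is $O(e^{-\nu n})$ in $C^r$, uniformly in $c$. Now \eqref{eq:leafbound} gives $\llangle u,\phi\rrangle=\llangle u,\varphi_n^*\phi\rrangle\to0$. As $\phi$ is arbitrary, $u=0$.

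The last assertion follows by reversing time.
\end{proof}

\section{Analysis near a closed orbit}\label{sec:local}

\subsection{Cross coordinates}

Let $p$ lie on a closed orbit $\gamma$. Choose a small transversal disc $\Sigma$ meeting $\gamma$ only at $p$, and $\delta>0$ such that $(z,t)\mapsto\varphi_tz$ embeds $\Sigma\times(-\delta,\delta)$. Let $F$ and $\rt$ be the first return map and return time near $p$. Take smooth coordinates $z=(x,y)$ centred at $p$ in which the local unstable and stable curves of $F$ are $\{y=0\}$ and $\{x=0\}$, and $dt\wedge dx\wedge dy$ is positive. Then
\[
F(x,y)=\big(x\,\mu(x,y),\ y\,\lambda(x,y)\big)
\]
with $\mu,\lambda$ smooth and non-vanishing near $0$. Let $Q=(-1,1)^2$. After dilating the coordinates, there is $\kappa\in(0,1)$ such that on $\overline Q$ we have $|\lambda|,|\mu|^{-1}\leq\kappa$, and the first partial derivatives of $\log|\lambda|$ and $\log|\mu|$ are bounded by $(1-\kappa)/4$. We may also assume that the compact tube
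\[
\mc{U}=\{\varphi_tz\mid z\in\overline Q,\ -\delta\leq t\leq\rt(z)\}
\]
is not all of $\M$.

The following parametrisation of long orbit segments goes back to Shilnikov \cite{Sh67}. We include a proof, since we need estimates on all derivatives.

\begin{lemma}\label{lemma:cross}
For $N\geq1$ and $(x,y)\in Q$ there is a unique orbit segment $z_j^N=(x_j^N,y_j^N)$, $0\leq j\leq N$, of $F$ in $Q$ with $x_N^N=x$ and $y_0^N=y$. It depends smoothly on $(x,y)$, and for every $r$,
\[
\|x_j^N\|_{C^r(Q)}\leq C_r\kappa^{N-j},\qquad\|y_j^N\|_{C^r(Q)}\leq C_r\kappa^j,
\]
with $C_r$ independent of $j$ and $N$.
\end{lemma}

\begin{proof}
Any such segment has the form $z_j=(\kappa^{N-j}\tilde x_j,\kappa^j\tilde y_j)$ with $(\tilde x,\tilde y)\in[-1,1]^{2N+2}$. The orbit equations and the boundary conditions are equivalent to
\[
\tilde x_j=x\prod_{i=j}^{N-1}\frac{1}{\kappa\mu(z_i)},\qquad\tilde y_j=y\prod_{i=0}^{j-1}\frac{\lambda(z_i)}{\kappa}.
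\]
Each product has modulus at most $1$, and $\sum_i(\kappa^{N-i}+\kappa^i)\leq2/(1-\kappa)$. Logarithmic differentiation shows that the right hand sides define a $\frac12$-contraction of the cube for the supremum norm. It also shows that their derivatives of each order in $(\tilde x,\tilde y,x,y)$ are bounded in that norm, independently of $N$. The unique fixed point lies in the interior of the cube. By the implicit function theorem it is smooth in $(x,y)$, with derivatives bounded independently of $N$.
\end{proof}

\emph{From now on $N$ is even.} The map $z_0^N$ is a diffeomorphism of $Q$ onto an open set, with inverse $z\mapsto(x(F^Nz),y(z))$. Since $x_0^N$ has the sign of $x$ and $y_N^N$ has the sign of $y$, both $z_0^N$ and $z_N^N=F^N\circ z_0^N$ preserve orientation. As $N\to\infty$,
\begin{equation}\label{eq:limits}
z_0^N\to\pi_s,\quad z_N^N\to\pi_u\quad\text{in }C^\infty,\qquad\text{where }\pi_s(x,y)=(0,y),\quad\pi_u(x,y)=(x,0).
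\end{equation}

Let $D=(\kappa,1)^2$. For $\beta\in C_c^\infty(D)$, put $\beta^{[N]}=\beta\circ(z_0^N)^{-1}$, extended by zero. Fix a real $\theta\in C_c^\infty((-\delta,0))$ of integral $1$. For real $\beta$, define a smooth function on $\M$, supported in the flow box, by
\begin{equation}\label{eq:bN}
b_N(\varphi_tz)=\theta(t)\beta^{[N]}(z).
\end{equation}
The functions $b_N$ are uniformly bounded and vanish on $\gamma$. Their supports are pairwise disjoint. Indeed, $x(F^Nz)>\kappa$ on $\supp\beta^{[N]}$, whereas $|x(F^Nz)|\leq\kappa$ on $\supp\beta^{[N']}$ if $N'>N$.

\subsection{Factorisation of products}

In the flow box $X=\partial_t$, and sections of $\Omega_0^k$ are $t$-dependent $k$-forms on $\Sigma$. The bundles $E_{u/s}^*$ do not depend on $t$, and we regard them as subbundles of $T^*\Sigma$. A flow invariant section of $\Omega_0^k$ becomes an $F$-invariant form on $\Sigma$.

\begin{lemma}\label{lemma:factor}
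Let $w\in\Du(\Sigma;\Omega^k)$ and $v\in\Ds(\Sigma;\Omega^{2-k})$, with $F^*v=v$ on $Q$. Then for $\beta\in C_c^\infty(D)$,
\[
\lim_{N\to\infty}\int_\Sigma\beta^{[N]}\,w\wedge v=\int_D\beta\;\pi_s^*w\wedge\pi_u^*v.
\]
The limit is zero unless $k=1$.
\end{lemma}

\begin{proof}
By invariance, $(z_0^N)^*v=(z_N^N)^*v$. Changing variables by $z_0^N$ turns the left hand integral into $\int_D\beta\,\iota_N^*(w\boxtimes v)$, where $\iota_N=(z_0^N,z_N^N):Q\to\Sigma\times\Sigma$. By \eqref{eq:limits}, $\iota_N\to\iota=(\pi_s,\pi_u)$. The wavefront set of $w\boxtimes v$ lies in $(E_u^*\times E_s^*)\setminus0$, and $d\iota^T(\xi,\zeta)=\zeta_x\,dx+\xi_y\,dy$. On $\{x=0\}$ a non-zero $\xi\in E_u^*$ has $\xi_y\neq0$, and on $\{y=0\}$ a non-zero $\zeta\in E_s^*$ has $\zeta_x\neq0$. So Lemma \ref{lemma:pullback} applies to $\iota$ together with the $\iota_N$ for large $N$, and gives the limit. The last claim holds because $\pi_s$ and $\pi_u$ have rank one.
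\end{proof}

For $u\in\Res_0^1$ and $v\in\Res_{0*}^1$, write $\pi_s^*u=u^s(y)\,dy$ and $\pi_u^*v=v^u(x)\,dx$. Let $\MM$ be the space of real $m\times m$ matrices.

\begin{prop}\label{prop:matrix}
For $b_N$ as in \eqref{eq:bN},
\[
\lim_{N\to\infty}\llangle b_Nu_j,v_i\rrangle=M(\beta)_{ij}:=-\langle v_i^u\otimes u_j^s,\beta\rangle.
\]
The linear map $M:C_c^\infty(D;\R)\to\MM$ is surjective.
\end{prop}

\begin{proof}
Integration in $t$ gives $\llangle b_Nu_j,v_i\rrangle=\int_\Sigma\beta^{[N]}u_j\wedge v_i$, so the limit comes from Lemma \ref{lemma:factor}. A short arc of $\{0\}\times(\kappa,1)$ is the projection along the flow of a strong stable arc. By Proposition \ref{prop:unique}, the $u_j^s$ are therefore linearly independent in $\mc{D}'((\kappa,1))$, and likewise the $v_i^u$. Their $m^2$ tensor products are then linearly independent real distributions on $D$, which is the surjectivity of $M$.
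\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Suppose the distribution is a measure on a non-empty open set $O$. Periodic points are dense, so we can place the closure of the flow box inside $O$. Choose $\beta$ with $\sum C_{ij}M(\beta)_{ij}\neq0$. The $b_N$ are uniformly bounded with disjoint supports, so their integrals against a finite measure tend to zero. This contradicts Proposition \ref{prop:matrix}.
\end{proof}

\subsection{Transport past the closed orbit}

To prescribe larger Jordan blocks we also need a uniform bound on
\[
K_N(\beta,w)=(F^N)_*\big(\beta^{[N]}w\big).
\]

\begin{lemma}\label{lemma:bounded}
If $(\beta_N)$ is bounded in $C_c^\infty(D)$ and $(w_N)$ is bounded in $\Du(Q;\Omega^1)$, then the forms $K_N=K_N(\beta_N,w_N)$ are bounded in $\Du(Q;\Omega^1)$ and are supported in a fixed compact subset of $Q$.
\end{lemma}

\begin{proof}
Each $K_N$ lies in $\Du$, since $F$ preserves $E_u^*$, and is supported in $z_N^N(\supp\beta_N)$. This gives the claim on supports, and it remains to consider large $N$. For a smooth $1$-form $\phi$,
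\begin{equation}\label{eq:test}
\int K_N\wedge\phi=\int_D\beta_N\,(z_0^N)^*w_N\wedge(z_N^N)^*\phi.
\end{equation}
By Lemma \ref{lemma:pullback} applied to $z_0^N\to\pi_s$, the $K_N$ are bounded in $\mc{D}'$.

Now let $\supp\chi\times V$ miss $E_u^*$. If $\supp\chi$ misses $\{y=0\}$, then $\chi K_N=0$ for large $N$. Otherwise $|\zeta_x|\geq c|\zeta|$ on $V$ for some $c>0$, because $E_u^*=\R\,dy$ on $\{y=0\}$. The supports of $\beta_N^{[N]}$ approach a compact part of $\{x=0\}$, so we may multiply $w_N$ by a fixed cutoff supported near that set. After decreasing $c$, the transforms $\widehat w_N$ then have a uniform polynomial bound, and decay rapidly on $\{|\xi_y|\leq c|\xi|\}$, uniformly in $N$. By \eqref{eq:test}, each component of $\widehat{\chi K_N}(\zeta)$ has the form
\[
\int\widehat w_N(\xi)\cdot\Big(\int_De^{i(\xi\cdot z_0^N-\zeta\cdot z_N^N)}\psi_N\,dx\,dy\Big)d\xi,
\]
with $\psi_N$ bounded in $C_c^\infty(D;\C^2)$. By \eqref{eq:limits}, the gradient of the phase is $(-\zeta_x,\xi_y)+o(1)(|\xi|+|\zeta|)$ as $N\to\infty$, and its higher derivatives are $O(|\xi|+|\zeta|)$.

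Let $\zeta\in V$. If $|\xi|\leq|\zeta|$ or $|\xi_y|\geq c|\xi|$, integration by parts shows that the inner integral is $O((1+|\xi|+|\zeta|)^{-k})$ for every $k$. For all other $\xi$ we have $|\xi|>|\zeta|$, and $\widehat w_N(\xi)$ decays rapidly. Both regions thus contribute $O(\langle\zeta\rangle^{-k})$ for every $k$, uniformly in $N$.
\end{proof}

\section{Jordan blocks under time changes}\label{sec:jordan}

If $m=0$, then $\Res_0^{1,\infty}(fX)=0$ for all $f$, and Theorem \ref{thm:main} follows from \eqref{eq:order}, \eqref{eq:CP} and \eqref{eq:full}. We assume $m\geq1$, fix the objects of Section \ref{sec:local}, and parametrise time changes by $a=1/f$.

\subsection{Reduction to a matrix of power series}

We set up a Grushin problem \cite{SZ07} for $P+sa$. All series in $s$ are formal.

Let $U:\C^m\to\mathscr{D}$ send the standard basis to $(u_j)$, and let $\ell w=(\llangle w,v_i\rrangle)_i\in\C^m$. Choose a real linear map $J:\C^m\to C^\infty(\M;\Omega_0^1)$ with $\ell J=1$. By Proposition \ref{prop:unique}, the $u_j$ are linearly independent on $\M\setminus\mc{U}$. So there is a map $\ell':\mathscr{D}\to\C^m$ with $\ell'U=1$, given by pairing with real smooth forms \emph{supported outside $\mc{U}$}. Set
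\[
G=(1-U\ell')(R+S\Pi)(1-J\ell).
\]
This operator is sequentially continuous on $\mathscr{D}$, and
\begin{equation}\label{eq:grushin}
PG=1-J\ell,\qquad\ell'G=0,\qquad GP=1-U\ell'.
\end{equation}
The first identity follows from \eqref{eq:solve} and the second is immediate. For the third, $\ell P=0$ shows that $GPw-w\in\ker P$, so $GPw-w=U\ell'(GPw-w)=-U\ell'w$. The first two identities determine $G$, so $G$ is real.

For $a\in C^\infty(\M;\R)$, define
\[
U_a=(1+sGa)^{-1}U,\qquad G_a=(1+sGa)^{-1}G,\qquad\ell_a=\ell(1-saG_a),
\]
and
\[
B(a)=\ell aU_a=\sum_{n\geq0}B_n(a)s^n,\qquad B_n(a)=(-1)^n\ell a(Ga)^nU\in\MM.
\]
Each $B_n$ comes from a separately continuous multilinear map on a Fr\'echet space, so it is a continuous polynomial of degree $n+1$. In particular $B_0(a)_{ij}=\llangle au_j,v_i\rrangle$. The next lemma is an instance of the classical relation between Jordan chains and the local Smith form \cite{GS71}.

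\begin{lemma}\label{lemma:smith}
Let $a\in\mc{T}$. Then $1/a\in\mc{T}_{\mathbf k}$ if and only if $B(a)$ has Smith normal form $\operatorname{diag}(s^{k_1-1},\dots,s^{k_m-1})$ over $\R[[s]]$.
\end{lemma}

\begin{proof}
For $w=\sum_{n<q}w_ns^n$ with $w_n\in\mathscr{D}$, the equation $(P+sa)w\equiv0\bmod s^q$ says that $Pw_0=0$ and $w_{n-1}=-a^{-1}Pw_n$. Thus $w\mapsto w_{q-1}$ identifies its solutions with $\ker(a^{-1}P)^q$.

Applying $G$ to the equation gives $(1+sGa)w\equiv U\ell'w$, so $w\equiv U_a\mathbf c$ with $\mathbf c=\ell'w$. Conversely, \eqref{eq:grushin} gives $\ell'U_a=1$ and $(P+sa)U_a=sJB(a)$. The solutions therefore correspond bijectively to the kernel of $sB(a)$ on $(\C[s]/s^q)^m$. If $B(a)$ has Smith exponents $d_i\leq\infty$ and $a^{-1}P$ has Jordan blocks of sizes $k_i$, we conclude that
\[
\sum_i\min(q,k_i)=\sum_i\min(q,d_i+1)\qquad\text{for all }q\geq1.
\]
Hence $d_i=k_i-1$ up to order.
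\end{proof}

We record two identities. If $h$ is a series with coefficients in $\mathscr{D}$ supported in $\mc{U}$, then $\ell'h=0$, and \eqref{eq:grushin} gives
\begin{equation}\label{eq:local}
G_a(P+sa)h=h,\qquad\ell_a(P+sa)h=\ell Ph=0.
\end{equation}
Next, $U_{a+b}=U_a-sG_abU_{a+b}$, so that $B(a+b)=B(a)+\ell_abU_{a+b}$. Iterating,
\begin{equation}\label{eq:born}
B(a+b)=B(a)+\sum_{r\geq1}(-s)^{r-1}\ell_a(bG_a)^{r-1}bU_a.
\end{equation}

\subsection{Perturbations supported near the closed orbit}

An orbit which meets $\supp b_N$ goes on to wind $N$ times around $\gamma$. This delay amplifies the effect of $b_N$ on $B_n$ by a factor of order $N^n$.

\begin{prop}\label{prop:asymptotic}
Fix $a\in\mc{T}$, $\beta\in C_c^\infty(D;\R)$ and $n\geq0$, and let $T=\int_0^{\rt(p)}a(\varphi_tp)\,dt>0$. As $N\to\infty$,
\[
B_n(a+\eps b_N)=B_n(a)+\eps\,\frac{(-NT)^n}{n!}\big(M(\beta)+o(1)\big)+\sum_{r=2}^{n+1}\eps^r\,O(N^{n+1-r}),
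\]
where the $o$ and $O$ terms do not depend on $\eps\in\R$.
\end{prop}

\begin{proof}
Call a sequence $(w_N)$ of series, with coefficients in a space $\Du$ or in $\C^m$, \emph{tame} if for every $k$ the coefficient of $s^k$, divided by $N^k$, is bounded. Tameness is preserved by $G_a$, by $\ell_a$ and by multiplication with $e^{-sNT}$. Let $\mc{S}$ consist of the finite sums of sequences $\theta\eta^{[N]}w_N$, where $\eta\in C_c^\infty(D)$ and $(w_N)$ is a tame sequence of sections of $\Omega_0^1$ over $Q\times(-\delta,\delta)$.

\smallskip
\emph{Step 1: solving along the tube.} Consider one such sequence. On $Q\times\R$ put $A(z,t)=\int_0^ta(\varphi_{t'}z)\,dt'$ and
\[
W_N(z,t)=e^{-sA(z,t)}\int_{-\infty}^te^{sA(z,t')}\theta(t')w_N(z,t')\,dt'.
\]
Then $(\partial_t+s\,\partial_tA)W_N=\theta w_N$. Moreover $W_N$ vanishes to the left of $\supp\theta$, and equals $e^{-sA}\overline w_N(z)$ to the right of it, for a series $\overline w_N$ of $1$-forms on $Q$. The integral is locally a superposition of translates in $t$ over a bounded range, and these translations preserve $E_u^*$. Hence $(W_N)$ is tame on $Q\times(-\delta,\delta)$ and $(\overline w_N)$ is tame on $Q$.

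Let $\rt_N$ be the $N$th return time and let $\Theta(t)=\int_t^\infty\theta$. Define $h_N$ as the pushforward of the compactly supported form
\[
\Theta(t-\rt_N(z))\,\eta^{[N]}(z)\,W_N(z,t)
\]
under the local diffeomorphism $(z,t)\mapsto\varphi_tz$. Its coefficients lie in $\mathscr{D}$ and are supported in $\mc{U}$. Set
\[
\sigma_N=\sum_{j=0}^{N-1}\Big(A\big(z_j^N,\rt(z_j^N)\big)-T\Big).
\]
Since $A(p,\rt(p))=T$, Lemma \ref{lemma:cross} shows that $(\sigma_N)$ is bounded in $C^\infty(Q)$. For $z=z_0^N(x,y)$ we have $A(z,\rt_N(z)+t)=NT+\sigma_N(x,y)+A(F^Nz,t)$. Using $\Theta'=-\theta$, we obtain
\begin{equation}\label{eq:transport}
\theta\eta^{[N]}w_N=(P+sa)h_N+e^{-sNT}g_N,\qquad g_N=\theta\,e^{-sA}K_N\big(\eta e^{-s\sigma_N},\overline w_N\big),
\end{equation}
where $g_N$ is written in the flow box. By Lemma \ref{lemma:bounded}, $(g_N)$ is tame in $\mathscr{D}$. If $w_N$ does not depend on $N$, then every coefficient of $g_N$ is bounded.

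\smallskip
\emph{Step 2: the terms with $r\geq2$.} By \eqref{eq:local} and \eqref{eq:transport},
\begin{equation}\label{eq:after}
\ell_a(\theta\eta^{[N]}w_N)=e^{-sNT}\ell_ag_N,\qquad G_a(\theta\eta^{[N]}w_N)=h_N+e^{-sNT}G_ag_N.
\end{equation}
Thus $\ell_a$ maps $\mc{S}$ to tame sequences. We have $y>\kappa$ on $\supp b_N$, while $|y_j^N|\leq\kappa$ for $j\geq1$. So only the initial passage through the flow box contributes to $b_Nh_N$, which gives
\[
b_Nh_N=\theta(\beta\eta)^{[N]}W_N.
\]
Together with \eqref{eq:after}, this shows that $b_NG_a$ maps $\mc{S}$ to itself. The columns of $b_NU_a$ belong to $\mc{S}$, so $\ell_a(b_NG_a)^{r-1}b_NU_a$ is tame for every $r$. By \eqref{eq:born}, the coefficient of $\eps^rs^n$ in $B(a+\eps b_N)$ is $O(N^{n+1-r})$.

\smallskip
\emph{Step 3: the linear term.} Apply \eqref{eq:after} with $\eta=\beta$ to the columns of $U_a$. This gives $\ell_ab_NU_a=e^{-sNT}L_N(s)$, where each coefficient of $L_N$ is bounded. By Proposition \ref{prop:matrix}, $L_N(0)=B_0(b_N)\to M(\beta)$. The coefficient of $s^n$ is therefore $\frac{(-NT)^n}{n!}(M(\beta)+o(1))$.
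\end{proof}

\subsection{Prescribing finite jets}

Let $\Phi_n=(B_0,\dots,B_n):\mc{T}\to\MM^{n+1}$.

\begin{prop}\label{prop:jets}
For every $n\geq0$:
\begin{enumerate}
\item[1.] At each $a\in\mc{T}$, the differential $D\Phi_n(a)$ is surjective, even when restricted to functions vanishing on $\gamma$.
\item[2.] If $\mc{O}\subset\mc{T}$ is non-empty and open for the uniform norm, then $\Phi_n(\mc{O})=\MM^{n+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop:asymptotic},
\[
\frac{n!}{(-NT)^n}\,D\Phi_n(a)b_N\to(0,\dots,0,M(\beta)).
\]
The range of the restricted differential is closed and $M$ is surjective, so this range contains $\{0\}\times\MM$. Item 1 follows by induction on $n$.

We also prove Item 2 by induction. For $n=0$ it suffices to show that the linear map $B_0$ sends every ball $\{b\in C^\infty\mid\|b\|_{C^0}<\eps\}$ onto $\MM$. Given $\beta$, put $b=L^{-1}\sum_{l=1}^Lb_{N+2l}$. The supports of the summands are disjoint, so $\|b\|_{C^0}<\eps$ for a large $L$ independent of $N$. Also $B_0(b)\to M(\beta)$ as $N\to\infty$. The image of the ball is thus a dense convex subset of $\MM$, and so equals $\MM$.

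Now let $n\geq1$ and $\mathbf C=(C_0,\dots,C_n)\in\MM^{n+1}$. By induction there is $a\in\mc{O}$ with $B_j(a)=C_j$ for $j<n$. Choose $\beta$ with $M(\beta)=C_n-B_n(a)$, and set $\eps_N=n!(-NT)^{-n}$. By Item 1, there is a finite-dimensional space $\mc{V}$ of functions vanishing on $\gamma$ which $D\Phi_n(a)$ maps isomorphically onto $\MM^{n+1}$. For small $g\in\mc{V}$, the function $a+g$ is positive and has the same $T$ as $a$. Apply Proposition \ref{prop:asymptotic} to $a+g$ and to each $B_j$, $j\leq n$. Since $\eps_N^rN^{j+1-r}\to0$ unless $r=1$ and $j=n$, we get
\[
\Psi_N(g):=\Phi_n(a+g+\eps_Nb_N)\longrightarrow\Psi(g):=\Phi_n(a+g)+(0,\dots,0,M(\beta)).
\]
These maps are polynomials on $\mc{V}$ of degree at most $n+1$, so pointwise convergence near $0$ implies local $C^1$ convergence. Now $\Psi(0)=\mathbf C$ and $D\Psi(0)$ is invertible. The inverse function theorem gives, for large $N$, elements $g^{(N)}\to0$ of $\mc{V}$ with $\Psi_N(g^{(N)})=\mathbf C$. Finally $a+g^{(N)}+\eps_Nb_N\to a$ uniformly, so this function lies in $\mc{O}$ for large $N$.
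\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $f\mapsto a=1/f$ is a diffeomorphism of $\mc{T}$, and a homeomorphism for the uniform norm. By Lemma \ref{lemma:smith}, $fX$ is semisimple if and only if $\det B_0(a)\neq0$. The map $B_0$ is linear, continuous and surjective, so this condition is open and dense. The table follows from \eqref{eq:CP}, \eqref{eq:full} and \eqref{eq:order}. This proves Item 1.

For Item 2, put $d_i=k_i-1$ and $n=d_1$. Identify $\MM^{n+1}$ with the $m\times m$ matrices over the ring $\mc{R}=\R[s]/s^{n+1}$. Let $\mc{Z}$ be the orbit of $\operatorname{diag}(s^{d_i})$ under left and right multiplication by $\mathrm{GL}_m(\mc{R})$. Smith exponents that are at most $n$ can be read off modulo $s^{n+1}$, so Lemma \ref{lemma:smith} gives
\[
\mc{T}_{\mathbf k}=\{f\in\mc{T}\mid\Phi_n(1/f)\in\mc{Z}\}.
\]
This set is uniformly dense by Item 2 of Proposition \ref{prop:jets}.

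The orbit $\mc{Z}$ is determined by the ranks of the induced maps on $(\R[s]/s^q)^m$, $q\leq n+1$. It is therefore locally closed, and hence an embedded submanifold. Its tangent space at $\operatorname{diag}(s^{d_i})$ consists of the matrices whose $(i,j)$ entry is divisible by $s^{\min(d_i,d_j)}$. Its codimension is thus
\[
\sum_{i,j}\min(d_i,d_j)=\sum_i(2i-1)d_i.
\]
By Item 1 of Proposition \ref{prop:jets}, $\mc{T}_{\mathbf k}$ is a submanifold of the same codimension.
\end{proof}

\section{Generic Anosov flows}\label{sec:generic}

We begin with another consequence of Lemma \ref{lemma:factor}.

\begin{lemma}\label{lemma:variation}
Let $u\in\Res_0^1$ and $0\neq v\in\Res_{0*}^1$. There is a smooth real vector field $Y$ such that
\[
\int_\M v(Y)\,\SRB^++\int_\M u(Y)\,\SRB^-\neq0.
\]
\end{lemma}

\begin{proof}
In the flow box, $\SRB^\pm=dt\wedge\omega^\pm$ and $\omega^+=\rho\,dx\wedge dy$ with $\rho\in\Du(\Sigma)$. Take $Y=b_N\partial_x$. By Lemma \ref{lemma:factor} with $k=1$ and with $k=0$, the two integrals are
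\[
-\int_\Sigma\beta^{[N]}(\rho\,dy)\wedge v\to\langle v^u\otimes\rho(0,\cdot),\beta\rangle,\qquad
\int_\Sigma\beta^{[N]}u(\partial_x)\,\omega^-\to0.
\]
By Proposition \ref{prop:unique}, neither $v^u$ nor $\rho(0,\cdot)$ vanishes identically on $(\kappa,1)$. Choose $\beta$ so that the first limit is non-zero, and take $N$ large.
\end{proof}

We need two known consequences of the perturbation theory of Guedes Bonthonneau \cite{GB20}.
\begin{enumerate}
\item[(P1)] The multiplicity $m_1^\infty$ is upper semicontinuous on $\mathscr{A}$ \cite[Section 6]{CP20}. By \eqref{eq:full}, so is $m_{1,0}^\infty$.
\item[(P2)] For $X\in\mathscr{A}$ there are anisotropic Sobolev spaces of forms $\mathbf H^+$ and $\mathbf H^-$, containing respectively the resonant and the coresonant forms of $X$ at zero, with the following properties. The forms $\SRB^\pm,\omega^\pm\in\mathbf H^\pm$ are $C^1$ functions of the vector field near $X$. The pairing $\int w\wedge w'$ is continuous on $\mathbf H^+\times\mathbf H^-$. So is the pairing $\lk(w,w')=\int\Delta^{-1}d^*w\wedge w'$ of $2$-forms, where $\Delta^{-1}$ is the Green operator of the Hodge Laplacian. See \cite[Lemma 5.2 and \S9.4]{CP25}.
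\end{enumerate}
For exact forms, Stokes' theorem shows that $\lk$ may be computed by pairing a primitive of either form with the other. In particular $\mc{H}=\lk(\omega^+,\omega^-)$.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
By \eqref{eq:CP}, we have $m_{1,0}^\infty\geq m_{1,0}\geq\max(b_1-1,0)$ on $\mathscr{A}$. By (P1), the set where both inequalities are equalities is open. To prove that it is dense, it suffices by Theorem \ref{thm:main} to show that the first case of the table is dense when $b_1\geq1$, and the fourth when $b_1=0$.

Let $X_\eps=X+\eps Y$, with associated forms $\omega_\eps^\pm$. For $v\in\Res_{0*}^1(X)$ we have $v(X_\eps)=\eps v(Y)$, and likewise for $u\in\Res_0^1(X)$. Hence (P2) gives
\begin{equation}\label{eq:first}
\int_\M v\wedge\omega_\eps^+=\eps\int_\M v(Y)\,\SRB^++o(\eps),\qquad
\int_\M u\wedge\omega_\eps^-=\eps\int_\M u(Y)\,\SRB^-+o(\eps).
\end{equation}

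Suppose that $b_1\geq1$ and $[\omega^+]=0$. By \cite[Lemma 3.5]{CP25} applied to $-X$, the closed elements of $\Res_{0*}^1$ form a space of dimension $b_1$. Take a non-zero $v$ in this space, and choose $Y$ by Lemma \ref{lemma:variation} with $u=0$. By \eqref{eq:first}, $\omega_\eps^+$ pairs non-trivially with the closed form $v$ for small $\eps\neq0$, so $[\omega_\eps^+]\neq0$. The condition $[\omega^+]\neq0$ is thus dense, and it is open by (P2). By time reversal the same holds for $[\omega^-]\neq0$. Hence the first case is dense.

Suppose that $b_1=0$ and $\mc{H}(X)=0$. Then $\omega^+=du$ and $\omega^-=dv$, with $u\in\Res_0^1$ and $0\neq v\in\Res_{0*}^1$. By bilinearity, (P2) and \eqref{eq:first},
\begin{align*}
\mc{H}(X_\eps)&=\lk(\omega_\eps^+,\omega^-)+\lk(\omega^+,\omega_\eps^-)+\lk(\omega_\eps^+-\omega^+,\omega_\eps^--\omega^-)\\
&=\eps\Big(\int_\M v(Y)\,\SRB^++\int_\M u(Y)\,\SRB^-\Big)+o(\eps).
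\end{align*}
With $Y$ from Lemma \ref{lemma:variation}, this is non-zero for small $\eps\neq0$. Hence the fourth case is dense. The values of $m_{\mathrm R}(0)$ follow from \eqref{eq:order}.
\end{proof}

\end{document}
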